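\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{definitionx}{Definition}
\renewcommand{\thedefinitionx}{\Alph{definitionx}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\W}{\mathcal{W}}

\title{Hardy's uncertainty principle for convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find the sharp constant in the uncertainty principles of Hardy and Morgan on $\R^d$ when decay is measured in two arbitrary norms, and more generally by two even convex weights of superlinear growth. For norms, it is the norm of a vector-valued Hilbert transform on disjointly supported functions. In Hardy's case it takes the value predicted by polar duality only for ellipsoids. For the cube it has order $\log d$, whereas Gaussians require $\sqrt d$. We also characterize the norms on phase space that give a Gaussian bound for some Wigner distribution, and prove that their unit balls have symplectic capacity at least $\pi$. This extends a theorem of de Gosson and Luef from ellipsoids to all symmetric convex bodies.
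\end{abstract}
\maketitle

\section{Introduction}
Hardy's uncertainty principle says that a non-zero function and its Fourier transform cannot both decay faster than $e^{-\pi x^2}$~\cite{hardy}. Morgan found the sharp constant when the Gaussians are replaced by exponentials of conjugate powers~\cite{morgan}. Both theorems are cases of a general problem, considered by Gelfand and Shilov~\cite[Chapter~1]{gs}: which pairs of majorants for $|f|$ and $|\hat f|$ allow a non-zero function? Further sharp results can be found in~\cite{bdj,hormander1991,nazarov}. The recent papers~\cite{dv,neyt} treat the problem for Gelfand--Shilov spaces, where the majorants are radial and may be dilated by unspecified constants.

Here we look for the exact threshold in $\R^d$ when the majorants are not radial. By a \emph{body} we mean a compact, convex, origin-symmetric set $K$ with non-empty interior. Its norm is $\|\cdot\|_K$ and its polar body is $K^\circ$. The Fourier transform and the Wigner distribution are
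\[
\hat f(\xi):=\int_{\R^d}f(x)e^{-2\pi ix\cdot\xi}\,dx,\qquad
W_f(x,\xi):=\int_{\R^d}f\Big(x+\frac t2\Big)\overline{f\Big(x-\frac t2\Big)}e^{-2\pi it\cdot\xi}\,dt.
\]
Throughout, $1<p,q<\infty$ and $\frac1p+\frac1q=1$.
\begin{definitionx}[Hardy classes of convex bodies]
Let $K,L\subset\R^d$ and $\Sigma\subset\R^{2d}$ be bodies, and let $f$ be a Schwartz function.
\begin{enumerate}
\item[(i)] We write $f\in E_p(K,L)$ if, for some $C$ and $N$,
\[
|f(x)|\le C(1+|x|)^Ne^{-\frac{2\pi}{p}\|x\|_K^p}\quad\text{and}\quad
|\hat f(\xi)|\le C(1+|\xi|)^Ne^{-\frac{2\pi}{q}\|\xi\|_L^q}.
\]
\item[(ii)] We write $f\in\W(\Sigma)$ if, for some $C$ and $N$,
\[
|W_f(x,\xi)|\le C(1+|x|+|\xi|)^Ne^{-2\pi\|(x,\xi)\|_\Sigma^2}.
\]
\end{enumerate}
\end{definitionx}
For ellipsoids and $p=2$ both classes are understood, and the answers have a geometric form. Let $c(\Sigma)$ be the Ekeland--Hofer--Zehnder capacity of $\Sigma$, that is, the least action of a closed characteristic on $\partial\Sigma$. The Euclidean unit ball has capacity $\pi$.
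\begin{theoremx}[Bonami--Demange--Jaming~\cite{bdj}, de Gosson~\cite{degosson2017}]\label{thm:ellipsoids}
If $K$ and $L$ are ellipsoids, then $E_2(K,L)\neq\{0\}$ if and only if $L^\circ\subset K$.
\end{theoremx}
\begin{theoremx}[de Gosson--Luef~\cite{gl2007,gl2009}]\label{thm:gl}
If $\Sigma$ is an ellipsoid, then $\W(\Sigma)\neq\{0\}$ if and only if $c(\Sigma)\ge\pi$.
\end{theoremx}
The two conditions make sense for all bodies, and they have been put forward as general geometric forms of the uncertainty principle~\cite{degosson2021,gl2009}. This leads to two questions.
\begin{question}\label{q:two}
For which bodies is $E_p(K,L)$ non-trivial? Is $L^\circ\subset K$ the right condition when $p=2$?
\end{question}
\begin{question}\label{q:wigner}
For which bodies is $\W(\Sigma)$ non-trivial? Is $c(\Sigma)\geq\pi$ necessary?
\end{question}
As far as we know, the thresholds have been found only in cases where one-dimensional arguments match explicit examples. To see the gap between the two, let $t(K)$ be the infimum of all $t>0$ with $E_2(K,tK^\circ)\ne\{0\}$. Hardy's theorem on lines gives $t(K)\ge1$. The Gaussian $e^{-\pi\|x\|_B^2}$ of an ellipsoid $B$ lies in this class exactly when $t^{-1}K\subset B\subset K$. Thus $t(K)$ lies between $1$ and the Banach--Mazur distance from $K$ to the Euclidean ball, which is $\sqrt d$ for the cube. We answer both questions for all bodies.

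\section{Main results}
Let $\T=\R/\mathbb Z$. Integrals without a domain are taken over $\T$. The Hilbert transform
\[
Hv(t):=\operatorname{p.v.}\int v(s)\cot(\pi(t-s))\,ds
\]
acts on functions $v:\T\to\R^d$ coordinatewise. We write $L^p(K)$ for $L^p(\T;\R^d)$ with the values measured in $\|\cdot\|_K$. Two functions $u,v$ are \emph{disjointly supported} if $|u||v|=0$ almost everywhere. The constant that answers Question~\ref{q:two} is
\begin{equation}\label{eq:constant}
\hh_p(K,L):=\sup\Big\{\int u\cdot Hv:\ \|u\|_{L^q(K^\circ)}\le1,\ \|v\|_{L^p(L^\circ)}\le1\Big\},
\end{equation}
where the supremum is over bounded, measurable, disjointly supported $u,v:\T\to\R^d$. It is finite by the theorem of M.~Riesz.

\begin{theorem}\label{thm:bodies}
Let $K,L\subset\R^d$ be bodies. Then $E_p(K,L)\ne\{0\}$ if and only if $\hh_p(K,L)\le1$.
\end{theorem}
Since $\hh_p(K,tL)=t^{-1}\hh_p(K,L)$, this determines the critical dilation, and shows that $t(K)=\hh_2(K,K^\circ)$. The following consequences show that neither polar duality nor Gaussians give the right answer in general. Let $\|H\|_K$ be the operator norm of $H$ on $L^2(K)$.

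\begin{corollary}\label{cor:hardy}
Let $K\subset\R^d$ be a body.
\begin{enumerate}
\item[(i)] We have $t(K)\ge1$, with equality if and only if $K$ is an ellipsoid.
\item[(ii)] We have $\frac12\|H\|_K\le t(K)\le\|H\|_K$.
\item[(iii)] Let $K$ be the unit ball of $\ell_r^d$, where $d\ge2$ and $1\le r\le\infty$, and let $r'$ be the conjugate exponent. Then, with absolute constants,
\[
t(K)\asymp\min\big\{\max\{r,r'\},\,\log d\big\}.
\]
\end{enumerate}
\end{corollary}
For comparison, Gaussians require $t\ge d^{|1/2-1/r|}$ in part~(iii). By the theorems of Burkholder and Bourgain~\cite[Chapter~5]{hnvw}, part~(ii) also characterizes UMD spaces: a real Banach space is UMD if and only if $t(K)$ is bounded over the unit balls of its finite-dimensional subspaces.

For $p\neq 2$ the constant can be evaluated for many bodies besides ellipsoids.
\begin{corollary}\label{cor:morgan}
Let $1<p<2$, and suppose that $(\R^d,\|\cdot\|_K)$ embeds isometrically in $L^p$. Then $E_p(K,tK^\circ)\ne\{0\}$ if and only if $t\ge|\cos(\pi p/2)|^{-1/p}$.
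\end{corollary}
\begin{proof}
For $d=1$, Morgan's theorem~\cite[Theorem~1.4]{bdj} and Theorem~\ref{thm:bodies} show that the scalar constant~\eqref{eq:constant} is $m:=|\cos(\pi p/2)|^{-1/p}$. In other words, $m$ is the best constant in $\|1_EHv\|_p\le m\|v\|_p$ for scalar $v$ vanishing on $E$. By Fubini's theorem the inequality extends to functions with values in a subspace of $L^p$, so $\hh_p(K,K^\circ)\le m$. For the reverse inequality, let $u$ and $v$ be scalar functions times unit vectors $u_0,v_0$ with $u_0\cdot v_0=1$.
\end{proof}
This applies, for instance, to $\ell_r^d$ with $p\le r\le2$.

Homogeneity is not needed. By a \emph{weight} we mean an even convex function $\varphi:\R^d\to[0,\infty)$ with $\varphi(0)=0$ and $\varphi(x)/|x|\to\infty$ as $|x|\to\infty$. Its Legendre transform $\varphi^*(u):=\sup_x(u\cdot x-\varphi(x))$ is again a weight. We call $\lambda\ge0$ \emph{admissible} for two weights $\varphi,\psi$ if there is a constant $C_0$ such that
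\begin{equation}\label{eq:admissible}
\lambda\int u\cdot Hv\le\int\varphi^*(u)+\int\psi^*(v)+C_0
\end{equation}
for all bounded, disjointly supported $u,v$. The admissible numbers form an interval, whose supremum we denote by $\Delta(\varphi,\psi)$.

\begin{theorem}\label{thm:weights}
Let $\varphi,\psi$ be weights on $\R^d$, let $a,b>0$, and consider the functions $f\in L^1(\R^d)$ with
\begin{equation}\label{eq:two-weights}
\sup_x|f(x)|e^{2\pi\varphi(ax)}+\sup_\xi|\hat f(\xi)|e^{2\pi\psi(b\xi)}<\infty.
\end{equation}
\begin{enumerate}
\item[(i)] If $ab>\Delta(\varphi,\psi)$, then every such function vanishes.
\item[(ii)] If $ab<\Delta(\varphi,\psi)$, then there is such a function with $f\not\equiv0$.
\end{enumerate}
\end{theorem}

We turn to Question~\ref{q:wigner}. Here the support condition disappears.
\begin{theorem}\label{thm:wigner}
Let $\Sigma\subset\R^{2d}$ be a body. Then $\W(\Sigma)\ne\{0\}$ if and only if
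\begin{equation}\label{eq:wigner-condition}
2\int u\cdot Hv\le\int\|(u,v)\|_{\Sigma^\circ}^2\quad\text{for all bounded measurable }u,v:\T\to\R^d.
\end{equation}
\end{theorem}
The necessity part of Theorem~\ref{thm:gl} remains true for every body, with the same constant. In the plane there is a complete geometric answer.
\begin{theorem}\label{thm:cap}
Let $\Sigma\subset\R^{2d}$ be a body.
\begin{enumerate}
\item[(i)] If $\W(\Sigma)\ne\{0\}$, then $c(\Sigma)\ge\pi$.
\item[(ii)] If $d=1$, then $\W(\Sigma)\ne\{0\}$ if and only if $\Sigma$ contains a centered ellipse of area $\pi$.
\end{enumerate}
\end{theorem}
\begin{remark}\label{rem:converse}
No lower bound on the capacity is sufficient in all dimensions. Let $\Sigma_K:=\{\|x\|_K^2+\|\xi\|_{K^\circ}^2\le1\}$. By Theorem~\ref{thm:wigner}, $\W(t\Sigma_K)\ne\{0\}$ if and only if $t^2\ge\|H\|_K$. On the other hand, $c(t\Sigma_K)\ge t^2$, as we check in Section~\ref{sec:cap}. Taking $K$ to be the cube gives bodies with capacity of order at least $\log d$ for which the class is trivial.
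\end{remark}
\begin{remark}
If $\hh_p(K,L)<1$, then Theorem~\ref{thm:bodies}, applied to slightly smaller bodies, gives a non-zero function with $N=0$. We do not decide whether $N=0$ is possible when $\hh_p(K,L)=1$.
\end{remark}

The proofs follow the scheme by which Lysen~\cite{lysen} obtained sharp sampling thresholds in the one-dimensional Hardy class. There, decay in time and in frequency are both read as upper bounds for the Phragm\'en--Lindel\"of indicator of one entire function, and these are compared with a lower bound for the indicator. Sharpness comes from an entire function with a prescribed indicator, whose Fourier transform is estimated by a contour shift. In $\R^d$, sectors in complex lines do not give the sharp lower bound, so we use arbitrary analytic discs. The real and imaginary parts of a disc are conjugate functions, which is how $H$ appears. For Theorem~\ref{thm:cap} we return to trigonometric convexity, as in~\cite[Lemma~3]{lysen}, and apply it in every symplectic plane.

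Two further ingredients are borrowed. The duality between Hilbert transform inequalities and plurisubharmonic minorants is known from~\cite{hkv,oy}. Constructing functions with prescribed decay from subharmonic minorants and $\bar\partial$-estimates is familiar from Beurling--Malliavin theory; see~\cite{cohen,koosis}.

\section{Indicators in several variables}
From now on, $C$ denotes constants that may change from line to line.

\subsection{Entire-function tools}
The next two theorems take the place of canonical products. An \emph{analytic disc} is a holomorphic map $F$ from a neighborhood of $\overline{\mathbb D}$ to $\C^d$.
\begin{theoremx}[Poletsky~\cite{poletsky}, Bu--Schachermayer~\cite{bs}]\label{thm:poletsky}
Let $\Omega:\C^d\to[-\infty,\infty)$ be upper semicontinuous. Then
\[
V(z):=\inf\Big\{\int\Omega\big(F(e^{2\pi it})\big)\,dt:\ F\text{ is an analytic disc with }F(0)=z\Big\}
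\]
is plurisubharmonic or identically $-\infty$, and $V\le\Omega$.
\end{theoremx}
\begin{theoremx}[Theorems~4.4.4 and 4.4.5 in~\cite{hormander}]\label{thm:hormander}
If $V$ is plurisubharmonic on $\C^d$ and $V(0)>-\infty$, then there is an entire function $f$ with $f(0)=1$ and
\[
\int_{\C^d}|f(z)|^2e^{-2V(z)}(1+|z|^2)^{-3d}\,dm(z)<\infty.
\]
\end{theoremx}

\subsection{Indicator lower bounds from analytic discs}
Let $f\not\equiv0$ be entire on $\C^d$ and bounded on every tube $|\Im z|\le R$. We record its size in time and frequency in the single function
\[
h_f(u,v):=\sup_{x\in\R^d}\big(\log|f(x-iv)|+2\pi u\cdot x\big),\qquad(u,v)\in\R^{2d}.
\]
It is lower semicontinuous, takes values in $(-\infty,\infty]$, and is finite at the origin.
\begin{lemma}\label{lem:lower}
Let $a=(u,v):\T\to\R^{2d}$ be bounded and measurable, with mean $\bar a=(\bar u,\bar v)$. Then
\begin{equation}\label{eq:disc}
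h_f(\bar a)+2\pi\int u\cdot Hv\le\int h_f(a).
\end{equation}
The function $h_f$ is convex. If $h_f\le\omega$ for an even Borel function $\omega:\R^{2d}\to(-\infty,\infty]$, then
\begin{equation}\label{eq:even}
2\pi\int u\cdot Hv\le\int\omega(a)-h_f(0).
\end{equation}
\end{lemma}
\begin{proof}
Let $G:\mathbb D\to\C^d$ be the holomorphic map with boundary values $v+iHv$ and $G(0)=\bar v$. Its real part is bounded, so $f(s-iG)$ is a bounded holomorphic function for each $s\in\R^d$. Jensen's inequality and the definition of $h_f$ give
\[
\log|f(s-i\bar v)|\le\int\log|f(s+Hv-iv)|\le\int h_f(a)-2\pi\bar u\cdot s-2\pi\int u\cdot Hv.
\]
Moving the last two terms to the left and taking the supremum over $s$ proves~\eqref{eq:disc}.

For an arc $I$ we have $\int H1_I=\int1_IH1_I=0$. Hence $\int u\cdot Hv=0$ when $a$ takes one value on $I$ and another on its complement. In that case~\eqref{eq:disc} says that $h_f$ is convex. Finally, apply~\eqref{eq:disc} to $a$ and $-a$, add the results, and use $h_f(\bar a)+h_f(-\bar a)\ge2h_f(0)$ to obtain~\eqref{eq:even}.
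\end{proof}

\subsection{Entire functions with a prescribed majorant}
The following converse says that analytic discs are the only obstruction.
\begin{lemma}\label{lem:existence}
Let $(\Omega_\alpha)_{\alpha\in A}$ be a countable family of continuous real functions on $\C^d$, and let $\Omega:=\inf_\alpha\Omega_\alpha$. Suppose that there is a constant $C_1$ such that
\begin{equation}\label{eq:hypothesis}
\int\Omega_{\alpha(t)}\big(Hy(t)-iy(t)\big)\,dt\ge-C_1
\end{equation}
for all smooth $y:\T\to\R^d$ and all measurable $\alpha:\T\to A$ with finitely many values. Then there is an entire function $f\not\equiv0$ such that
\begin{equation}\label{eq:pointwise}
|f(z)|\le C\delta^{-d}(1+|z|)^{3d}\exp\Big(\sup_{|w-z|\le\delta}\Omega(w)\Big)\quad\text{for all }z\in\C^d,\ 0<\delta\le1.
\end{equation}
\end{lemma}
\begin{proof}
The function $\Omega$ is upper semicontinuous. Let $F$ be an analytic disc with $F(0)=0$, and write its boundary values as $x-iy$. Since $iF=y+ix$ on the circle, we have $x=Hy$. By~\eqref{eq:hypothesis}, the minimum of any finitely many $\Omega_\alpha$ has integral at least $-C_1$ along the boundary of $F$. By monotone convergence, so does $\Omega$.

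The function $V$ of Theorem~\ref{thm:poletsky} therefore satisfies $V(0)\ge-C_1$. Let $f$ be given by Theorem~\ref{thm:hormander}. The sub-mean value inequality for $|f|^2$ on the ball $B(z,\delta)$, together with $V\le\Omega$, gives~\eqref{eq:pointwise}.
\end{proof}

\subsection{Relaxing the support condition}
To verify~\eqref{eq:hypothesis} for two weights, we use a standard random splitting argument.
\begin{lemma}\label{lem:relax}
Suppose that~\eqref{eq:admissible} holds with $\lambda=1$. Then, for all bounded measurable $u,v:\T\to\R^d$ and $\theta:\T\to[0,1]$,
\[
\int\theta u\cdot H\big((1-\theta)v\big)\le\int\theta\varphi^*(u)+\int(1-\theta)\psi^*(v)+C_0.
\]
\end{lemma}
\begin{proof}
Both sides are continuous under bounded almost everywhere convergence. We may therefore assume that $u,v,\theta$ take constant values $u_j,v_j,\theta_j$ on the arcs $I_j$ of a finite partition. Form a random set $E$ by including each $I_j$ independently with probability $\theta_j$. Since $\int1_{I_j}H1_{I_j}=0$,
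\[
\mathbb E\int1_Eu\cdot H(1_{E^c}v)=\sum_{j\ne k}\theta_j(1-\theta_k)\,u_j\cdot v_k\int1_{I_j}H1_{I_k}=\int\theta u\cdot H\big((1-\theta)v\big).
\]
Apply~\eqref{eq:admissible} to $1_Eu$ and $1_{E^c}v$, take expectations, and use $\varphi^*(0)=\psi^*(0)=0$.
\end{proof}

\section{Proofs of the Hardy--Morgan results}
\subsection{Proof of the two-weight theorem}
\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Replacing $\varphi,\psi$ by $\varphi(a\,\cdot),\psi(b\,\cdot)$ divides the admissible numbers by $ab$. It is therefore enough to prove two statements. First, a non-zero solution of~\eqref{eq:two-weights} with $a=b=1$ makes every $\mu\in(0,1)$ admissible. Second, if $1$ is admissible, then for each $\mu\in(0,1)$ there is a non-zero solution with $a=b=\mu$.

Let $f\not\equiv0$ satisfy~\eqref{eq:two-weights} with $a=b=1$. Then $h_f(u,0)\le2\pi\varphi^*(u)+C$. By Fourier inversion $f$ is entire, and since $v\cdot\xi\le\mu\psi^*(v/\mu)+\mu\psi(\xi)$,
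\[
|f(x-iv)|\le\int_{\R^d}|\hat f(\xi)|e^{2\pi v\cdot\xi}\,d\xi\le Ce^{2\pi\psi^*(v/\mu)}.
\]
Thus $f$ is bounded on tubes and $h_f(0,v)\le2\pi\psi^*(v/\mu)+C$. Apply~\eqref{eq:even} with $\omega(u,v)=2\pi\varphi^*(u)+2\pi\psi^*(v/\mu)+C$ when $|u||v|=0$, and $\omega=\infty$ otherwise. Replacing $v$ by $\mu v$, we see that $\mu$ is admissible.

Now assume that $1$ is admissible. For rational $\theta\in(0,1)$ and $u\in\mathbb Q^d$, put
\[
\Omega_{\theta,u}(x-iy):=2\pi\Big[(1-\theta)\psi^*\Big(\frac{y}{1-\theta}\Big)+\theta\varphi^*(u)-\theta u\cdot x\Big].
\]
Lemma~\ref{lem:relax} with $v=y/(1-\theta)$ is exactly condition~\eqref{eq:hypothesis} for this family. Moreover, $\inf_u(\varphi^*(u)-u\cdot x)=-\varphi(x)$. Hence Lemma~\ref{lem:existence} gives an entire function $f\not\equiv0$ such that
\begin{equation}\label{eq:main-bound}
|f(x-iy)|\le C\delta^{-d}(1+|x|+|y|)^{3d}\sup_{x',y'}\exp\Big(2\pi(1-\theta)\psi^*\Big(\frac{y'}{1-\theta}\Big)-2\pi\theta\varphi(x')\Big)
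\end{equation}
for all $0<\theta<1$ and $0<\delta\le1$. The supremum is over $|x'-x|\le\delta$ and $|y'-y|\le\delta$, and $C$ does not depend on $\theta$ or $\delta$.

Fix $0<\mu<1$ and take $\delta=1$. If $g$ is a weight and $0<\rho<1$, then convexity gives
\begin{equation}\label{eq:convexity}
g(\rho s)\le\rho g(s')+(1-\rho)g\Big(\frac{\rho(s-s')}{1-\rho}\Big),
\end{equation}
and the last term is bounded when $|s-s'|$ is bounded. Take $y=0$ and $\theta\in(\mu,1)$ in~\eqref{eq:main-bound}, and use~\eqref{eq:convexity} with $g=\varphi$ and $\rho=\mu$. Since $\varphi$ is superlinear,
\[
|f(x)|\le C(1+|x|)^{3d}e^{-2\pi(\theta/\mu)\varphi(\mu x)}\le Ce^{-2\pi\varphi(\mu x)}.
\]
Next take $1-\theta=\rho=\sqrt\mu$. By~\eqref{eq:convexity} with $s=y'/\mu$ and $s'=y/\mu$, we have $\rho\psi^*(y'/\rho)\le\mu\psi^*(y/\mu)+C$. Superlinearity again absorbs the polynomial factors, and so
\[
|f(x-iy)|\le Ce^{-|x|}e^{2\pi\psi^*(y/\mu)}.
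\]
This bound justifies the contour shift
\begin{equation}\label{eq:shift}
|\hat f(\xi)|\le e^{-2\pi y\cdot\xi}\int_{\R^d}|f(x-iy)|\,dx\qquad(y\in\R^d).
\end{equation}
Minimizing over $y$ gives $|\hat f(\xi)|\le Ce^{-2\pi\psi(\mu\xi)}$.
\end{proof}

\subsection{The critical case for two bodies}
\begin{proof}[Proof of Theorem~\ref{thm:bodies}]
Let $\varphi=\frac1p\|\cdot\|_K^p$ and $\psi=\frac1q\|\cdot\|_L^q$, so that $\varphi^*=\frac1q\|\cdot\|_{K^\circ}^q$ and $\psi^*=\frac1p\|\cdot\|_{L^\circ}^p$. If $\lambda\hh_p(K,L)\le1$, then $\lambda$ is admissible by Young's inequality. The converse follows by applying~\eqref{eq:admissible} to $s^{1/q}u$ and $s^{1/p}v$ and letting $s\to\infty$. Hence $\Delta(\varphi,\psi)=1/\hh_p(K,L)$, and this number is itself admissible.

A function in $E_p(K,L)$ satisfies~\eqref{eq:two-weights} for all $a,b<1$. By Theorem~\ref{thm:weights}(i), it vanishes if $\hh_p(K,L)>1$.

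Suppose that $\hh_p(K,L)\le1$, and let $f$ be the function in~\eqref{eq:main-bound}. We have seen that $f$ and $\hat f$ decay exponentially, so $f$ is a Schwartz function. Put $R:=2+|x|+|y|$ and $\delta:=R^{-p}$. Then $\varphi(x')=\varphi(x)+O(1)$ and $\psi^*(y')=\psi^*(y)+O(1)$ in~\eqref{eq:main-bound}.

For $y=0$ choose $\theta=1-\delta$. The term $\delta\psi^*(y'/\delta)$ is bounded, and so is $\delta\varphi(x)$. Therefore
\[
|f(x)|\le CR^{(3+p)d}e^{-2\pi\varphi(x)}.
\]
For general $y$ choose $\theta=(2+|y|)^{-p}$. Then $(1-\theta)^{1-p}\psi^*(y')=\psi^*(y)+O(1)$, and hence
\[
\int_{\R^d}|f(x-iy)|\,dx\le Ce^{2\pi\psi^*(y)}\int_{\R^d}R^{(3+p)d}e^{-2\pi\theta\varphi(x)}\,dx\le C(2+|y|)^{(4+p)d}e^{2\pi\psi^*(y)}.
\]
Given $\xi$, there is a $y$ with $y\cdot\xi-\psi^*(y)=\psi(\xi)$ and $|y|\le C|\xi|^{q-1}$. Inserting it in~\eqref{eq:shift} shows that $f\in E_p(K,L)$.
\end{proof}

\subsection{Estimates for the Hardy threshold}
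We need the following form of Beurling's theorem.
\begin{theoremx}[Theorem~1.1 in~\cite{bdj}]\label{thm:bdj}
If $f\in L^2(\R^d)$ and
\[
\int_{\R^d}\int_{\R^d}\frac{|f(x)||\hat f(\xi)|e^{2\pi|x\cdot\xi|}}{(1+|x|+|\xi|)^N}\,dx\,d\xi<\infty
\]
for some $N$, then $f(x)=P(x)e^{-\pi x\cdot Ax}$ for a polynomial $P$ and a real positive definite matrix $A$.
\end{theoremx}
\begin{proof}[Proof of Corollary~\ref{cor:hardy}]
If $K$ is an ellipsoid, its Gaussian shows that $t(K)\le1$. Conversely, suppose that $t:=t(K)\le1$. By Theorem~\ref{thm:bodies} there is a non-zero $f\in E_2(K,tK^\circ)$. Since $2|x\cdot\xi|\le\|x\|_K^2+\|\xi\|_{K^\circ}^2$, Theorem~\ref{thm:bdj} applies. Comparing decay along generic rays, we get
\[
x\cdot Ax\ge\|x\|_K^2\quad\text{and}\quad\xi\cdot A^{-1}\xi\ge t^{-2}\|\xi\|_{K^\circ}^2.
\]
By duality, the second inequality says that $x\cdot Ax\le t^2\|x\|_K^2$. Thus $t=1$ and $K$ is an ellipsoid, which proves~(i).

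The upper bound in~(ii) follows from~\eqref{eq:constant}. For the lower bound, apply Lemma~\ref{lem:relax} with $\varphi^*=\frac{t(K)}2\|\cdot\|_{K^\circ}^2$, $\psi^*=\frac{t(K)}2\|\cdot\|_K^2$, $C_0=0$ and $\theta=\frac12$. It gives $\int u\cdot Hv\le2t(K)$ for all bounded $u,v$ in the unit balls of $L^2(K^\circ)$ and $L^2(K)$.

For~(iii) it remains to estimate $\|H\|_K$, which is unchanged when $r$ is replaced by $r'$. By Fubini's theorem and the theorem of M.~Riesz, $H$ has norm $O(s)$ on $L^s(\T;\ell_s^d)$ for $s\ge2$. For $s\ge4$, the Calder\'on--Zygmund decomposition gives a weak type $(1,1)$ bound $O(s)$, and Marcinkiewicz interpolation gives the bound $O(s)$ on $L^2(\T;\ell_s^d)$; see~\cite[Section~5.6]{grafakos}. For $2\le s\le4$ the same bound follows by interpolating between $\ell_2^d$ and $\ell_4^d$. If $r\ge s:=\max\{2,\log d\}$, then the norms of $\ell_r^d$ and $\ell_s^d$ differ by a factor of at most $e$. This proves the upper bound.

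For the lower bound we may assume that $r\le2$ and, by~(i), that $d\ge8$. Let $v$ equal the $j$th standard basis vector on $[\frac{j-1}d,\frac jd)$. Suppose that $t$ lies in the $k$th arc and $2\le n\le d/4$. The coordinate of $Hv(t)$ with index $k-n+1$ modulo $d$ is at least $\frac1d\cot\frac{\pi n}d\ge\frac1{2\pi n}$. With $D:=\lfloor\min\{d/4,e^{r'}\}\rfloor$, H\"older's inequality gives
\[
\|Hv(t)\|_{\ell_r^d}\ge D^{-1/r'}\sum_{n=2}^D\frac1{2\pi n}\ge\frac1{2\pi e}\sum_{n=2}^D\frac1n.
\]
The last sum is comparable to $\min\{r',\log d\}$, while $\|v\|_{L^2(K)}=1$.
\end{proof}

\section{Proofs of the phase-space results}
\subsection{Proof of the Wigner criterion}
\begin{proof}[Proof of Theorem~\ref{thm:wigner}]
Let $f\in\W(\Sigma)$ be non-zero. Since $|\hat f(\xi)|^2=\int_{\R^d}W_f(x,\xi)\,dx$, the Fourier transform has Gaussian decay. Hence $f$ is entire and bounded on tubes. The identity
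\[
f\Big(x+\frac t2\Big)\overline{f\Big(x-\frac{\bar t}2\Big)}=\int_{\R^d}W_f(x,\xi)e^{2\pi it\cdot\xi}\,d\xi
\]
holds for real $t$, and both sides are entire in $t$. Taking $t=-2iv$, we obtain
\[
|f(x-iv)|^2e^{4\pi u\cdot x}=\int_{\R^d}W_f(x,\xi)e^{4\pi(u\cdot x+v\cdot\xi)}\,d\xi.
\]
For $0<\mu<1$ we have $2(u\cdot x+v\cdot\xi)\le\mu\|(x,\xi)\|_\Sigma^2+\mu^{-1}\|(u,v)\|_{\Sigma^\circ}^2$. It follows that
\begin{equation}\label{eq:wigner-indicator}
h_f(a)\le\frac\pi\mu\|a\|_{\Sigma^\circ}^2+C_\mu\qquad(a\in\R^{2d}).
\end{equation}
Apply~\eqref{eq:even} to $(su,sv)$, divide by $s^2$, and let $s\to\infty$ and then $\mu\to1$. This proves~\eqref{eq:wigner-condition}.

Conversely, assume~\eqref{eq:wigner-condition}. The functions
\[
\Omega_u(x-iy):=\pi\|(u,y)\|_{\Sigma^\circ}^2-2\pi u\cdot x,\qquad u\in\mathbb Q^d,
\]
satisfy~\eqref{eq:hypothesis} with $C_1=0$. Lemma~\ref{lem:existence} gives an entire function $f\not\equiv0$ such that, for all $x,y,u\in\R^d$ and $0<\delta\le1$,
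\begin{equation}\label{eq:wigner-bound}
|f(x-iy)|\le C\delta^{-d}(1+|x|+|y|)^{3d}\exp\big(\Omega_u(x-iy)+C\delta(1+|u|+|y|)\big).
\end{equation}
Choosing $u=x/|x|$ shows that $f$ decays exponentially on every tube. So $f$ is a Schwartz function, and we may shift $t$ to $t-2iy$ in the definition of $W_f$:
\[
|W_f(x,\xi)|\le e^{-4\pi y\cdot\xi}\int_{\R^d}\Big|f\Big(x+\frac t2-iy\Big)f\Big(x-\frac t2-iy\Big)\Big|\,dt.
\]
Fix $(x,\xi)$, put $R:=2+|x|+|\xi|$, and choose $(u,y)$ with
\[
u\cdot x+y\cdot\xi=\|(u,y)\|_{\Sigma^\circ}^2=\|(x,\xi)\|_\Sigma^2.
\]
Then $|u|+|y|\le CR$. Estimate the factor at $x\pm\frac t2-iy$ by~\eqref{eq:wigner-bound}, with $\delta=1/R$ and with $u\pm\frac{t}{R|t|}$ in place of $u$. The two exponents add up to
\[
2\pi\|(u,y)\|_{\Sigma^\circ}^2-4\pi u\cdot x-\frac{2\pi|t|}R+O(1).
\]
Integrating in $t$ gives $|W_f(x,\xi)|\le CR^{9d}e^{-2\pi\|(x,\xi)\|_\Sigma^2}$.
\end{proof}

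\subsection{Trigonometric convexity in symplectic planes}
Let $\sigma((u,v),(u',v')):=u\cdot v'-v\cdot u'$ be the symplectic form. We use the Phragm\'en--Lindel\"of principle in the following form~\cite[Lecture~8]{levin}. If $r^2g(\theta)$ is a continuous subharmonic function of $re^{i\theta}$, then
\begin{equation}\label{eq:trig}
g(\varepsilon)\sin2\theta\le g(0)\sin(2\theta-2\varepsilon)+g(\theta)\sin2\varepsilon\qquad\Big(0<\varepsilon<\theta<\frac\pi2\Big).
\end{equation}
\begin{lemma}\label{lem:two-point}
If $\W(\Sigma)\ne\{0\}$, then there is a norm $\nu\le\|\cdot\|_{\Sigma^\circ}$ on $\R^{2d}$ with the following property. Whenever $\nu(a)=1$ and $n$ is a linear functional with $n(a)=1$ and $|n|\le\nu$, we have
\begin{equation}\label{eq:two-point}
n(b)^2+\sigma(a,b)^2\le\nu(b)^2\quad\text{for all }b\in\R^{2d}.
\end{equation}
\end{lemma}
\begin{proof}
Let $f\in\W(\Sigma)$ be non-zero, and define its indicator
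\[
\kappa(a):=\limsup_{s\to\infty}\frac{\max\{h_f(sa),h_f(-sa)\}}{\pi s^2}.
\]
By Lemma~\ref{lem:lower} and~\eqref{eq:wigner-indicator}, $\kappa$ is convex, even and homogeneous of degree two, and $0\le\kappa\le\|\cdot\|_{\Sigma^\circ}^2$. Thus $\nu:=\sqrt\kappa$ is a seminorm.

Let $\sigma(a_1,a_2)=1$, and identify $\zeta\in\C$ with $(\Re\zeta)a_1+(\Im\zeta)a_2$. The circle
\[
(u(t),v(t))=a_0+r(a_1\cos2\pi t-a_2\sin2\pi t)
\]
satisfies $\int u\cdot Hv=r^2/2$. By~\eqref{eq:disc}, the functions $h_f(\pm\zeta)-\pi|\zeta|^2$ have the sub-mean value property. This property passes to their maximum and, by~\eqref{eq:wigner-indicator} and Fatou's lemma, to the upper limit. Since $\kappa$ is continuous, we conclude that
\begin{equation}\label{eq:subharmonic}
\kappa(\zeta)-|\zeta|^2\text{ is subharmonic.}
\end{equation}
In particular, the mean of $\kappa$ over $|\zeta|=1$ is at least $1$. If $\nu(a_1)=0$, this fails for the pair $(sa_1,a_2/s)$ when $s$ is large. Every non-zero vector can serve as $a_1$, so $\nu$ is a norm.

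If $\sigma(a,b)=0$, then~\eqref{eq:two-point} follows from $|n|\le\nu$. Otherwise take
\[
a_1:=a,\qquad a_2:=\frac{b-n(b)a}{\sigma(a,b)}.
\]
Then $\sigma(a_1,a_2)=1$ and $n(a_2)=0$, and $b$ corresponds to $\zeta=n(b)+i\sigma(a,b)$. The function $g(\theta):=\kappa(e^{i\theta})-1$ satisfies $g(0)=0$, and $|n|\le\nu$ gives $g(\varepsilon)\ge-\sin^2\varepsilon$. By~\eqref{eq:subharmonic} and~\eqref{eq:trig}, for $0<\theta<\frac\pi2$,
\[
g(\theta)\ge-\lim_{\varepsilon\to0^+}\frac{\sin^2\varepsilon\,\sin2\theta}{\sin2\varepsilon}=0.
\]
The same argument applies to $g(-\theta)$. Since $g$ is continuous and $\pi$-periodic, it is non-negative everywhere. Hence $\kappa(\zeta)\ge|\zeta|^2$, which is~\eqref{eq:two-point}.
\end{proof}

\subsection{Proof of the capacity bound}\label{sec:cap}
We compute capacities by Clarke's dual action principle.
\begin{theoremx}[Clarke; see Section~2 of~\cite{ao}]\label{thm:clarke}
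For a body $\Sigma\subset\R^{2d}$,
\[
c(\Sigma)=\inf_\gamma\frac\pi4\int_0^\pi\|\gamma'(t)\|_{\Sigma^\circ}^2\,dt,
\]
where $\gamma$ runs over the closed curves in $W^{1,2}([0,\pi];\R^{2d})$ with $\frac12\int_0^\pi\sigma(\gamma,\gamma')\,dt=1$.
\end{theoremx}
\begin{proof}[Proof of Theorem~\ref{thm:cap}]
For~(i), let $\nu$ be the norm of Lemma~\ref{lem:two-point} and let $\gamma$ be a curve as in Theorem~\ref{thm:clarke}. Translations preserve both integrals, so we may assume that $\gamma(0)=\gamma(\pi)=0$. Put $r:=\nu(\gamma)$. This function belongs to $W^{1,2}$ and vanishes at both endpoints.

Consider a point $t$ at which $r$ and $\gamma$ are differentiable and $r(t)>0$. Let $n$ be a functional as in Lemma~\ref{lem:two-point} for $a=\gamma(t)/r(t)$. The function $r-n(\gamma)$ is non-negative and vanishes at $t$, so $r'(t)=n(\gamma'(t))$. By~\eqref{eq:two-point}, at this point
\[
2\sigma(\gamma,\gamma')\le2r\sqrt{\nu(\gamma')^2-(r')^2}\le r^2-(r')^2+\nu(\gamma')^2.
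\]
The inequality between the outer terms also holds almost everywhere on $\{r=0\}$, where $\gamma=0$ and $r'=0$. Wirtinger's inequality gives $\int_0^\pi r^2\le\int_0^\pi(r')^2$. Therefore
\[
4=2\int_0^\pi\sigma(\gamma,\gamma')\,dt\le\int_0^\pi\nu(\gamma')^2\,dt\le\int_0^\pi\|\gamma'\|_{\Sigma^\circ}^2\,dt,
\]
and $c(\Sigma)\ge\pi$.

For~(ii), assume that $\W(\Sigma)\ne\{0\}$, and fix $a$ and $n$ as in Lemma~\ref{lem:two-point}. The linear map $b\mapsto(n(b),\sigma(a,b))$ of the plane has determinant $1$. Hence the left-hand side of~\eqref{eq:two-point} is the square of the support function of a centered ellipse of area $\pi$. Since $\|\cdot\|_{\Sigma^\circ}$ is the support function of $\Sigma$, this ellipse lies in $\Sigma$. Conversely, if $B\subset\Sigma$ is a centered ellipse of area $\pi$, then $e^{-2\pi\|\cdot\|_B^2}$ is the Wigner distribution of a complex Gaussian, and this Gaussian belongs to $\W(\Sigma)$.
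\end{proof}

It remains to check the capacity estimate in Remark~\ref{rem:converse}. Let $\gamma=(u,v)$ be a curve as in Theorem~\ref{thm:clarke}. Since it is closed, $\|u(t)-u(0)\|_{K^\circ}\le\frac12\int_0^\pi\|u'\|_{K^\circ}$. Consequently,
\[
1=\int_0^\pi(u-u(0))\cdot v'\le\frac12\int_0^\pi\|u'\|_{K^\circ}\int_0^\pi\|v'\|_K\le\frac\pi4\int_0^\pi\big(\|u'\|_{K^\circ}^2+\|v'\|_K^2\big).
\]
The last integrand is $\|\gamma'\|_{\Sigma_K^\circ}^2$, so $c(t\Sigma_K)=t^2c(\Sigma_K)\ge t^2$.

\begin{thebibliography}{99}
\bibitem{ao} S.~Artstein-Avidan and Y.~Ostrover. A Brunn--Minkowski inequality for symplectic capacities of convex domains. \emph{Int. Math. Res. Not.}, 2008.
\bibitem{bdj} A.~Bonami, B.~Demange, and P.~Jaming. Hermite functions and uncertainty principles for the Fourier and the windowed Fourier transforms. \emph{Rev. Mat. Iberoamericana}, 19:23--55, 2003.
\bibitem{bs} S.~Bu and W.~Schachermayer. Approximation of Jensen measures by image measures under holomorphic functions and applications. \emph{Trans. Amer. Math. Soc.}, 331:585--608, 1992.
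\bibitem{cohen} A.~Cohen. Fractal uncertainty in higher dimensions. \emph{Ann. of Math.}, 202, 2025.
\bibitem{dv} A.~Debrouwere and J.~Vindas. On the non-triviality of certain spaces of analytic functions. Hyperfunctions and ultrahyperfunctions of fast growth. arXiv:1608.07859.
\bibitem{gs} I.~M. Gelfand and G.~E. Shilov. \emph{Generalized Functions}, Vol.~3. Academic Press, 1967.
\bibitem{degosson2017} M.~de Gosson. Two geometric interpretations of the multidimensional Hardy uncertainty principle. \emph{Appl. Comput. Harmon. Anal.}, 42:143--153, 2017.
\bibitem{degosson2021} M.~de Gosson. Quantum polar duality and the symplectic camel: a new geometric approach to quantization. \emph{Found. Phys.}, 51, 2021.
\bibitem{gl2007} M.~de Gosson and F.~Luef. Quantum states and Hardy's formulation of the uncertainty principle: a symplectic approach. \emph{Lett. Math. Phys.}, 80:69--82, 2007.
\bibitem{gl2009} M.~de Gosson and F.~Luef. Symplectic capacities and the geometry of uncertainty. \emph{Phys. Rep.}, 484:131--179, 2009.
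\bibitem{grafakos} L.~Grafakos. \emph{Classical Fourier Analysis}, 3rd edition. Springer, 2014.
\bibitem{hardy} G.~H. Hardy. A theorem concerning Fourier transforms. \emph{J. London Math. Soc.}, 8:227--231, 1933.
\bibitem{hkv} B.~Hollenbeck, N.~J. Kalton, and I.~E. Verbitsky. Best constants for some operators associated with the Fourier and Hilbert transforms. \emph{Studia Math.}, 157:237--278, 2003.
\bibitem{hormander} L.~H\"ormander. \emph{An Introduction to Complex Analysis in Several Variables}, 3rd edition. North-Holland, 1990.
\bibitem{hormander1991} L.~H\"ormander. A uniqueness theorem of Beurling for Fourier transform pairs. \emph{Ark. Mat.}, 29:237--240, 1991.
\bibitem{hnvw} T.~Hyt\"onen, J.~van Neerven, M.~Veraar, and L.~Weis. \emph{Analysis in Banach Spaces}, Vol.~I. Springer, 2016.
\bibitem{koosis} P.~Koosis. La plus petite majorante surharmonique et son rapport avec l'existence des fonctions enti\`eres de type exponentiel jouant le r\^ole de multiplicateurs. \emph{Ann. Inst. Fourier}, 33:67--107, 1983.
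\bibitem{levin} B.~Ya. Levin. \emph{Lectures on Entire Functions}. Amer. Math. Soc., 1996.
\bibitem{lysen} T.~K. Lysen. Discrete Pauli pairs. arXiv:2605.23079, 2026.
\bibitem{morgan} G.~W. Morgan. A note on Fourier transforms. \emph{J. London Math. Soc.}, 9:187--192, 1934.
\bibitem{nazarov} F.~L. Nazarov. Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type. \emph{Algebra i Analiz}, 5(4):3--66, 1993.
\bibitem{neyt} L.~Neyt. Optimal Beurling--H\"ormander-type uncertainty principles and nontriviality of Gelfand--Shilov spaces. arXiv:2611.26041, 2026.
\bibitem{oy} A.~Os\k{e}kowski and I.~Yaroslavtsev. The Hilbert transform and orthogonal martingales in Banach spaces. \emph{Int. Math. Res. Not.}, 2021.
\bibitem{poletsky} E.~A. Poletsky. Plurisubharmonic functions as solutions of variational problems. \emph{Proc. Sympos. Pure Math.}, 52, Part~1:163--171, 1991.
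\end{thebibliography}
\end{document}
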